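# Curves on arbitrary smooth complete intersections: the optimal range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^n_{\mathbb C}$, $n\ge5$, be any smooth hypersurface of degree $d$. If $n\ge 2d-2$, we prove that the space of rational curves of each degree on $X$ is irreducible and of the expected dimension. If $n\ge 2d$, the same holds for maps of large degree from any fixed curve. Both bounds are optimal, and we prove the corresponding optimal statements for all smooth complete intersections. We also prove the de Jong–Debarre conjecture for complete intersections. The main tool is a nonvanishing theorem for adjoint bundles on arbitrary subvarieties of $X$, obtained by extending an exterior power argument of Beheshti.

## 1. Introduction

We work over $\mathbb C$. Throughout, $X\subset\mathbb P^n$ is a smooth complete intersection of multidegree $(d_1,\dots,d_s)$, with all $d_i\ge2$, and
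$$m=\dim X=n-s\ge2,\qquad \iota=n+1-\sum d_i,\qquad l=\lfloor m/2\rfloor .$$
We write $H$ for the hyperplane class and for its pullbacks, so that $K_X=-\iota H$.

Let $C$ be a smooth projective connected curve of genus $g$. Let $\operatorname{Mor}_e(C,X)$ be the scheme of maps $f:C\to X$ with $\deg f^*H=e$. Each of its components has dimension at least the *expected dimension*
$$v(e)=\iota e+m(1-g).$$

For a *general* hypersurface of degree $d\le n-2$, the space $\operatorname{Mor}_e(\mathbb P^1,X)$ is irreducible of dimension $v(e)$. This is due to Riedl and Yang [RY], following Harris–Roth–Starr [HRS] and Beheshti–Kumar [BK]. See [JLR] for dimension results in higher genus.

The problem we solve is to find the range in which this holds for *every* smooth $X$. For the dimension, the question is posed explicitly in the introduction of [BR].

### Previous results

For an arbitrary smooth hypersurface of degree $d$, the following was known.

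* **Small $d$.** Coskun and Starr [CS] treated cubics. Lehmann and Tanimoto [LT] proved the dimension statement for quartics of dimension at least five.
* **All $e$.** Browning and Vishe [BV] proved irreducibility and the expected dimension by the circle method. Browning and Sawin [BSa] improved their range to $n\ge(2d-1)2^{d-1}$. For complete intersections of equal degrees, see [BVY].
* **Higher genus.** Hase-Liu [HL1] treated large $e$ when $n>2^d(d-1)$.
* **Point counts.** Recently Hase-Liu [HL3] proved the underlying asymptotic formula over $\mathbb F_q(t)$, for large $q$, in the quadratic range $n+1>2d(d-1)$.
* **Fixed $e$.** Beheshti and Riedl [BR] treated the range $d\le(n+e)/(e+1)$, including the Kontsevich compactification.
* **Lines.** Yu [Yu] recently proved the de Jong–Debarre conjecture: the space of lines has the expected dimension when $d\le n$. Canning [Can] conjectured the same for all smooth Fano complete intersections, and proved it when $\sum d_i\le7$.

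### New results

**Theorem A.** *Suppose that $m\ge4$.*

*(a) If $2\iota>m$, then for every $e\ge1$ the scheme $\operatorname{Mor}_e(\mathbb P^1,X)$ is an irreducible, normal, local complete intersection of dimension $v(e)$.*

*(b) If $2\iota>m+2$, the same holds for $\operatorname{Mor}_e(C,X)$, for every curve $C$ of genus $g$ and every $e>(2m+2)g$.*

*(c) The conditions on $\iota$ are optimal for every $n$ and every multidegree. If $2\iota\le m$, there is a smooth $X$ with $\dim\operatorname{Mor}_e(C,X)>v(e)$ for every $C$ and all large $e$. If $m<2\iota\le m+2$, there is a smooth $X$ such that, for every $C$ of positive genus and all large $e$, the scheme $\operatorname{Mor}_e(C,X)$ is reducible or has dimension greater than $v(e)$.*

For hypersurfaces, the conditions in (a) and (b) are $n\ge2d-2$ and $n\ge2d$.

We also obtain a sharp result in each fixed degree. A map $f:\mathbb P^1\to X$ is *free* if $f^*T_X$ is globally generated.

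**Theorem B.** *Let $e\ge1$ and put $\delta(e)=l+(\iota-l-1)e$. The locus of non-free maps in $\operatorname{Mor}_e(\mathbb P^1,X)$ has dimension at most*
$$v(e)-\min\{e+1,\ \delta(e)\}.$$

*(a) If $\delta(e)\ge0$, then $\operatorname{Mor}_e(\mathbb P^1,X)$ is a local complete intersection of pure dimension $v(e)$.*

*(b) If $\delta(e)\ge2$ and $m\ge4$, it is irreducible and normal.*

*(c) If $\delta(e)<0$ and $X$ is a Fermat hypersurface, its dimension exceeds $v(e)$.*

Thus, for $n\ge3$, the space $\operatorname{Mor}_e(\mathbb P^1,X)$ has the expected dimension for every smooth hypersurface of degree $d$ in $\mathbb P^n$ if and only if
$$d\ \le\ \Big\lfloor\frac n2\Big\rfloor+1+\frac1e\Big\lfloor\frac{n-1}2\Big\rfloor .$$

For $e=1$ this reads $d\le n$, so we obtain a different proof of the de Jong–Debarre conjecture. In general $\delta(1)=\iota-1$, and $\operatorname{Mor}_1(\mathbb P^1,X)$ is a $\mathrm{PGL}_2$-bundle over the Fano scheme of lines. Hence Theorem B(a) proves Canning's conjecture: *on every smooth Fano complete intersection, the Fano scheme of lines has pure dimension $\iota+m-3$.*

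Both theorems come from the following statement, in which $X$ need not be Fano. For $0\le r\le m$, put
$$\alpha(r)=\max\{\iota-r,\ \min(r,m-r)+1\}.$$

**Theorem C.** *Let $Y$ be a smooth projective variety of dimension $m-r$, and let $f:Y\to X$ be generically finite onto its image. Then*
$$H^0\big(Y,K_Y+\alpha(r)H\big)\neq0 .$$

Recall the Fujita invariant $a(Y,H)=\min\{t: K_Y+tH\text{ is pseudoeffective}\}$. We have $a(X,H)=\iota$.

**Corollary D.** *Let $f:Y\to X$ be as in Theorem C, with $\dim Y\ge1$.*

*(a) If $f$ is not dominant and $2\iota>m+2$, then $a(Y,H)\le\iota-1$.*

*(b) If $f$ is dominant of degree at least $2$ and $\iota\ge3$, then $a(Y,H)\le\iota-\frac12$.*

So when $2\iota>m+2$ there are no accumulating maps to $X$, and the exceptional set proposed in [LST] for Manin's conjecture is empty. Results of this kind were known for general hypersurfaces of low degree [HL2] and, for subvarieties of arbitrary smooth hypersurfaces, in an exponential range [HL1].

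### The method

The key idea is from Beheshti [Beh, §3]. She considers a smooth surface $S\to X$ swept out by rational curves and takes an exterior power of the normal sequence of $S\to X\subset\mathbb P^n$. The Euler sequence controls the term coming from $\mathbb P^n$, and what remains is a constraint on $H^1$ of a twist of $\omega_S$. No genericity of $X$ is needed. A related argument appears in [BSt].

We apply this idea to the whole variety swept out by a family of curves, in any codimension $r$. The $r$-th exterior power then involves the groups $H^i(Y,K_Y+tH)$ for all $i\le r$, including negative $t$. The additional observation is Lemma 2.1: the higher groups all vanish as soon as $K_Y+(r+1)H$ has no sections.

The principle that adjoint divisors on subvarieties control families of curves is due to Lehmann–Tanimoto [LT], and to Lehmann–Riedl–Tanimoto [LRT] in higher genus. We prove the explicit form we need.

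Besides resolution of singularities and other textbook facts, we use the following.

* **Kawamata–Viehweg vanishing** [Laz, §4.3]. If $L$ is nef and big on a smooth projective variety $Y$, then $H^i(Y,K_Y+L)=0$ for $i>0$.
* **Connectedness** [Laz, §3.3]. The common zero set of fewer than $N$ forms of positive degree on $\mathbb P^N$ is nonempty and connected.
* **Deformations of maps** [Kol, II.1]. The tangent space to $\operatorname{Mor}_e(C,X)$ at $f$ is $H^0(C,f^*T_X)$. If $H^1(C,f^*T_X)=0$, the scheme is smooth of dimension $v(e)$ at $f$.

Varieties are irreducible, and $\dim\emptyset=-\infty$.

## 2. Adjoint bundles on subvarieties

**Lemma 2.1.** *Let $Y$ be a nonempty smooth projective scheme of pure dimension $k$, with a morphism to $\mathbb P^n$ that is generically finite on each component. Let $j\ge0$, and suppose that $H^0(Y,K_Y+(j+1)H)=0$. Then $k>j$, and*
$$H^i(Y,K_Y+tH)=0\qquad\text{for }1\le i\le j\text{ and all }t\in\mathbb Z .$$

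*Proof.* A line bundle on a nonempty finite scheme has a nonzero section, so $k\ge1$. This settles the case $j=0$. Let $j\ge1$ and argue by induction on $j$.

Let $Y'\subset Y$ be the preimage of a general hyperplane. It is nonempty, and by Bertini's theorem it is smooth of pure dimension $k-1$. It contains no component of the locus where $Y\to\mathbb P^n$ fails to be quasi-finite. Hence $Y'\to\mathbb P^n$ is generically finite on each component. Adjunction gives exact sequences
$$0\to\mathcal O_Y(K_Y+tH)\to\mathcal O_Y(K_Y+(t+1)H)\to\mathcal O_{Y'}(K_{Y'}+tH)\to0. \tag{1}$$
Since $H$ is nef and big on each component of $Y$, we have
$$H^i(Y,K_Y+tH)=0\qquad(i\ge1,\ t\ge1). \tag{2}$$

Take $t=j$ in (1). The hypothesis and (2) give $H^0(Y',K_{Y'}+jH)=0$. As $H$ is base point free, $H^0(Y',K_{Y'}+tH)=0$ for all $t\le j$. By induction, $k-1>j-1$, and $H^i(Y',K_{Y'}+tH)=0$ for $1\le i\le j-1$ and all $t$.

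Now let $1\le i\le j$ and $t\le0$. We have shown that $H^{i-1}(Y',K_{Y'}+tH)=0$. So (1) gives an injection
$$H^i(Y,K_Y+tH)\hookrightarrow H^i(Y,K_Y+(t+1)H).$$
Iterating, the left side injects into $H^i(Y,K_Y+H)$, which is zero by (2). ∎

**Proof of Theorem C.** Put $k=m-r$, and suppose that $H^0(Y,K_Y+\alpha(r)H)=0$. Then $H^0(Y,K_Y+tH)=0$ for all $t\le\alpha(r)$.

Apply Lemma 2.1 with $j=\min(r,k)$. It gives $k>j$, so $j=r$. Therefore
$$H^0(Y,K_Y+(\iota-r)H)=0,\qquad H^i(Y,K_Y+tH)=0\quad(1\le i\le r,\ t\in\mathbb Z). \tag{3}$$

Let $A=N^\vee_{X/\mathbb P^n}(1)=\bigoplus_i\mathcal O_X(1-d_i)$ and $B=\mathcal O_X^{\oplus(n+1)}$. Because $X$ is smooth, the conormal and Euler sequences give inclusions of subbundles
$$A\subset\Omega_{\mathbb P^n}(1)|_X\subset B .$$
Thus $P=B/A$ is a vector bundle, and $\Omega_X(1)$ is a subbundle of $P$.

The differential of $f$ is generically injective. Its top exterior power is therefore a nonzero map
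$$\omega_Y^{-1}\longrightarrow f^*{\textstyle\bigwedge^k}T_X\cong f^*\big(\Omega_X^r(\iota)\big)\subset f^*\big(({\textstyle\bigwedge^r}P)(\iota-r)\big).$$
With $L=\mathcal O_Y(K_Y+(\iota-r)H)$, this says that
$$H^0\big(Y,L\otimes f^*{\textstyle\bigwedge^r}P\big)\ne0. \tag{4}$$

On the other hand, the $r$-th exterior power of $0\to A\to B\to P\to0$ is the exact Koszul complex of vector bundles
$$0\to S^rA\to S^{r-1}A\otimes B\to\cdots\to A\otimes{\textstyle\bigwedge^{r-1}}B\to{\textstyle\bigwedge^r}B\to{\textstyle\bigwedge^r}P\to0 .$$
It stays exact after pulling back to $Y$ and tensoring with $L$. We obtain a resolution of $L\otimes f^*\bigwedge^rP$ whose $i$-th term is
$$E_i=L\otimes f^*\big(S^iA\otimes{\textstyle\bigwedge^{r-i}}B\big),\qquad 0\le i\le r .$$
The bundle $E_0$ is a direct sum of copies of $L$, and each $E_i$ is a direct sum of line bundles of the form $\mathcal O_Y(K_Y+tH)$. By (3), $H^i(Y,E_i)=0$ for $0\le i\le r$. Splitting the resolution into short exact sequences gives $H^0(Y,L\otimes f^*\bigwedge^rP)=0$. This contradicts (4). ∎

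The condition $2\iota>m+2$ is equivalent to $\iota\ge l+2$. Since $\min(r,m-r)\le l$, we have
$$\alpha(r)\le\iota-1\qquad\text{if } 2\iota>m+2\text{ and }r\ge1. \tag{5}$$

**Proof of Corollary D.** Part (a) follows from Theorem C and (5).

For (b) we use a ramification divisor, in the spirit of [Sen]. The variety $X$ is simply connected. By purity of the branch locus, applied to the Stein factorization of $f$, the map $f$ is ramified along a prime divisor $R\subset Y$ whose image is a divisor. The Fujita invariant is a birational invariant, so we may blow up $Y$ and assume that $R$ is smooth. The ramification formula gives
$$H^0(Y,K_Y+\iota H-R)\ne0 .$$

Since $\iota\ge3$, we have $\alpha(1)=\iota-1$. Theorem C gives a nonzero section of $K_R+(\iota-1)H$. It extends to $Y$ because $H^1(Y,K_Y+(\iota-1)H)=0$, so
$$H^0(Y,K_Y+R+(\iota-1)H)\ne0 .$$
Multiplying the two sections shows that $2K_Y+(2\iota-1)H$ is effective. ∎

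## 3. Dimensions of families of maps

Let $M\subset\operatorname{Mor}_e(C,X)$ be a locally closed subvariety, where $e\ge0$. Let $\Sigma\subset C\times X$ be the closure of the image of
$$C\times M\to C\times X,\qquad(p,f)\mapsto(p,f(p)).$$
Write $r(M)$ for the codimension of $\Sigma$ in $C\times X$. Then $0\le r(M)\le m$.

If $r(M)=0$, generic smoothness shows that, for general $f\in M$, the sections in $T_fM\subset H^0(C,f^*T_X)$ generate $f^*T_X$ at a general point of $C$.

**Proposition 3.1.** *With $r=r(M)$, we have*
$$\dim M\le\alpha(r)\,e+(m-r)+2g .$$

*Proof.* Put $k=m-r$ and $\alpha=\alpha(r)\ge1$. Let $Z\to\Sigma$ be a projective resolution of singularities, and let $\pi:Z\to C$ be the projection.

We may replace $M$ by a dense open subset, so assume that $M$ is smooth. The dominant rational map $C\times M\dashrightarrow Z$ is defined outside a closed subset of codimension at least two. That subset does not dominate $M$. After shrinking $M$ again, we obtain a dominant morphism $\Phi:C\times M\to Z$ over $C$. Each $f\in M$ thus gives a section $\sigma_f$ of $\pi$.

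*Step 1: the normal bundle of a general section.* The bundle $N=\ker(\sigma_f^*T_Z\to T_C)$ has rank $k$ and degree $-K_Z\cdot\sigma_f+2g-2$. Differentiating $\Phi$ gives a map $T_fM\to H^0(C,N)$. It is injective, since its composition with $H^0(C,N)\to H^0(C,f^*T_X)$ is the natural inclusion.

For general $f$, these sections generate $N$ at a general point, because $\Phi$ is dominant. Hence there is an injection $\mathcal O_C^{\oplus k}\to N$ whose cokernel has length $\deg N$. It follows that
$$\dim M\le h^0(C,N)\le k+\deg N=k-K_Z\cdot\sigma_f+2g-2. \tag{6}$$

*Step 2: an effective divisor on $Z$.* Let $F$ be a general fibre of $\pi$. It is smooth of dimension $k$, and it is connected because $Z$ is irreducible and $\pi$ has a section. The map $F\to X$ is birational onto its image. By Theorem C,
$$H^0(F,K_F+\alpha H)\ne0 .$$
The divisor $\alpha H+F$ is the pullback of an ample divisor on $\Sigma$, so it is nef and big. Hence $H^1(Z,K_Z+\alpha H+F)=0$. Since $\mathcal O_Z(F)|_F$ is trivial, the restriction map
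$$H^0(Z,K_Z+\alpha H+2F)\to H^0(F,K_F+\alpha H)$$
is surjective. Thus $K_Z+\alpha H+2F$ is linearly equivalent to an effective divisor.

A general $\sigma_f$ is not contained in that divisor. Therefore $-K_Z\cdot\sigma_f\le\alpha e+2$. Substituting into (6) proves the proposition. ∎

**Corollary 3.2.** *For $e\ge1$, the locus of non-free maps in $\operatorname{Mor}_e(\mathbb P^1,X)$ has dimension at most $v(e)-\min\{e+1,\delta(e)\}$.*

*Proof.* Let $M$ be an irreducible component of this closed set, with its reduced structure, and put $r=r(M)$. A generically globally generated vector bundle on $\mathbb P^1$ is globally generated. Hence $r\ge1$.

We bound the two possible values of $\alpha(r)e+m-r$. First,
$$(\iota-r)e+m-r=v(e)-r(e+1)\le v(e)-(e+1).$$
Second,
$$\big(\min(r,m-r)+1\big)e+m-r\ \le\ (l+1)e+m-l=v(e)-\delta(e).$$
To check this, note that for $r\le l$ the left side equals $e+m+r(e-1)$, which is largest at $r=l$. For $r\ge l$, use $\min(r,m-r)\le l$ and $m-r\le m-l$. Now apply Proposition 3.1. ∎

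For arbitrary $C$, define the closed set of *obstructed* maps
$$O_e=\{f\in\operatorname{Mor}_e(C,X):H^1(C,f^*T_X)\ne0\}.$$

**Corollary 3.3.** *If $2\iota>m+2$, then for every $C$ and every $e\ge0$,*
$$\dim O_e\le(\iota-1)e+m-1+(m+2)g .$$

*Proof.* Let $D\subset C$ consist of $g$ general points, so that $H^0(C,\omega_C(-D))=0$. Let $M$ be an irreducible component of $O_e$. Let $M'$ be a reduced irreducible component of a nonempty fibre of the map $M\to X^g$ given by evaluation at $D$. Then
$$\dim M'\ge\dim M-mg .$$

For $f\in M'$ we have $T_fM'\subset H^0(C,f^*T_X(-D))$. By Serre duality there is a nonzero map $\varphi:f^*T_X\to\omega_C$. It sends $T_fM'$ into $H^0(C,\omega_C(-D))=0$. So all sections in $T_fM'$ lie in $\ker\varphi$, which has rank $m-1$. Hence $r(M')\ge1$.

Proposition 3.1 and (5) now give $\dim M'\le(\iota-1)e+m-1+2g$, and the claim follows. ∎

## 4. A criterion for irreducibility

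We compactify the space of maps by allowing base points. The Kontsevich compactification is not suitable here, since it can have boundary components of excess dimension [BR, §3.1].

**Proposition 4.1.** *Suppose that $\iota\ge3$, that $e\ge\max\{1,2g-1\}$, that $v(e)>g$, and that*
$$\dim O_{e-j}+j\le v(e)-2\qquad\text{for }0\le j\le e. \tag{7}$$
*Then $\operatorname{Mor}_e(C,X)$ is a nonempty, irreducible, normal, local complete intersection of dimension $v(e)$.*

*Proof.* Let $G_1,\dots,G_s$ be the equations of $X$. For $L\in\operatorname{Pic}^e(C)$, all positive powers of $L$ have vanishing $H^1$. Let $\mathbf P\to\operatorname{Pic}^e(C)$ be the projective bundle whose fibre over $L$ is the space of lines in $H^0(C,L)^{\oplus(n+1)}$. Let $Q\subset\mathbf P$ be the subscheme of tuples $u$ with
$$G_1(u)=\dots=G_s(u)=0 .$$
It is the zero scheme of a section of a vector bundle of rank $\sum_i h^0(L^{d_i})=\sum_i(d_ie+1-g)$. The difference between $\dim\mathbf P$ and this rank is
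$$g+(n+1)(e+1-g)-1-\sum_i(d_ie+1-g)=v(e).$$
So every component of $Q$ has dimension at least $v(e)$. The open subscheme of $Q$ consisting of tuples without common zeros is $\operatorname{Mor}_e(C,X)$.

*The scheme $Q$ is nonempty and connected.* Each fibre of $Q\to\operatorname{Pic}^e(C)$ is cut out in a projective space $\mathbb P^N$ by $N-(v(e)-g)<N$ forms. Hence each fibre is nonempty and connected. The map is proper and its target is connected, so $Q$ is connected.

*The boundary is small.* Suppose that $u\in Q$ has base divisor of degree $j\ge1$. Removing the base divisor leaves a map $C\to X$ of degree $e-j$. Such tuples are therefore parametrized by $\operatorname{Sym}^jC\times\operatorname{Mor}_{e-j}(C,X)$, which has dimension at most
$$j+\max\{v(e-j),\ \dim O_{e-j}\}.$$
We have $j+v(e-j)=v(e)-(\iota-1)j\le v(e)-2$. Together with (7), this shows that $Q\setminus\operatorname{Mor}_e(C,X)$ has dimension at most $v(e)-2$.

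*Conclusion.* By (7) with $j=0$, we also have $\dim O_e\le v(e)-2$. Thus $Q$ is smooth of dimension $v(e)$ outside a closed subset of dimension at most $v(e)-2$. That subset contains no component of $Q$.

It follows that $Q$ has pure dimension $v(e)$. It is therefore a local complete intersection, and in particular Cohen–Macaulay. It is regular in codimension one, so it is normal by Serre's criterion. Being connected and normal, it is irreducible. Finally, $\operatorname{Mor}_e(C,X)$ is a dense open subscheme of $Q$. ∎

## 5. Proofs of Theorems A and B, parts (a) and (b)

The bound on the non-free locus in Theorem B is Corollary 3.2.

**Theorem B(a).** Suppose that $\delta(e)\ge0$. The non-free locus has dimension at most $v(e)$, and the free locus is smooth of dimension $v(e)$. The scheme $\operatorname{Mor}_e(\mathbb P^1,X)$ is cut out in the smooth variety $\operatorname{Mor}_e(\mathbb P^1,\mathbb P^n)$ by $\sum_i(d_ie+1)$ equations, and
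$$\dim\operatorname{Mor}_e(\mathbb P^1,\mathbb P^n)-\sum_i(d_ie+1)=v(e).$$
Hence it is a local complete intersection of pure dimension $v(e)$.

**Theorem B(b).** The function $\delta$ is affine linear, with $\delta(0)=l\ge2$ and $\delta(e)\ge2$. So $\delta(e')\ge2$ for $0\le e'\le e$. In particular, $\iota=\delta(1)+1\ge3$.

Obstructed maps from $\mathbb P^1$ are not free. Corollary 3.2 therefore gives
$$\dim O_{e'}\le v(e')-2\qquad(1\le e'\le e),$$
and $O_0$ is empty. Since $v(e-j)+j\le v(e)$, condition (7) holds. Also $v(e)>0$, so Proposition 4.1 applies.

**Theorem A(a).** The condition $2\iota>m$ means $\iota\ge l+1$. Then $\delta(e)\ge l\ge2$ for every $e$, and Theorem B(a) and (b) apply.

**Theorem A(b).** Here $\iota\ge l+2\ge4$ and $e\ge(2m+2)g+1$. In particular, $e\ge\max\{1,2g-1\}$ and
$$v(e)-g=\iota e+m-(m+1)g>0 .$$
By Corollary 3.3, for $0\le j\le e$,
$$\begin{aligned}
\dim O_{e-j}+j&\le(\iota-1)e-(\iota-2)j+m-1+(m+2)g\\
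&\le v(e)-\big(e+1-(2m+2)g\big)\\
&\le v(e)-2 .
\end{aligned}$$
Proposition 4.1 completes the proof. ∎

## 6. Optimality

The examples are the classical ones containing large linear spaces; compare [BR, §3.1].

**Theorem A(c).** Fix a linear space $\Lambda\cong\mathbb P^l$ in $\mathbb P^n$. Let $X$ be a general complete intersection of the given multidegree containing $\Lambda$. By Bertini's theorem, $X$ is smooth away from $\Lambda$.

Along $\Lambda$, the Jacobian matrix of the equations is a general map
$$\mathcal O_\Lambda^{\oplus(n-l)}\to\bigoplus_{i=1}^s\mathcal O_\Lambda(d_i-1).$$
The corresponding Hom bundle is globally generated. So the locus where this map is not surjective is empty or has codimension $n-l-s+1=m-l+1$. Since $m-l+1>l$, it is empty. Thus $X$ is smooth.

For large $e$, the closed subset $\operatorname{Mor}_e(C,\Lambda)\subset\operatorname{Mor}_e(C,X)$ has dimension
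$$(l+1)e+l(1-g)=v(e)+(l+1-\iota)e+(m-l)(g-1).$$

If $2\iota\le m$, then $\iota\le l$, and this exceeds $v(e)$ for large $e$.

If $m<2\iota\le m+2$, then $\iota=l+1$, and this is at least $v(e)$ whenever $g\ge1$. The closed subset is proper: since $\iota\ge2$, the variety $X$ is covered by lines, and $C$ has maps of every large degree onto a line not contained in $\Lambda$. Hence $\operatorname{Mor}_e(C,X)$ cannot be irreducible of dimension $v(e)$. ∎

When $m\ge6$ we have $l\ge3$, so a general map $\mathbb P^1\to\Lambda$ of degree $e$ is an embedding. In that case the range in Theorem A(a) is optimal even if one considers only smooth rational curves.

**Theorem B(c).** Let $X=\{x_0^d+\dots+x_n^d=0\}$. Divide the $m+2$ coordinates into $l+1$ groups. All groups are pairs, except that the last is a triple when $m$ is odd. For each group, choose a point of $X$ whose coordinates outside that group are zero. These $l+1$ points span an $l$-plane contained in $X$.

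If $m$ is odd, the last point moves on a plane curve. This gives a one-parameter family of $l$-planes, any two of which meet only in a fixed $(l-1)$-plane.

For either parity of $m$, the maps of degree $e$ from $\mathbb P^1$ to these planes form a family of dimension
$$(l+1)e+l+(m-2l)=v(e)-\delta(e).$$
This exceeds $v(e)$ when $\delta(e)<0$. ∎
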